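\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[unicode,colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
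\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddc}{\tfrac{i}{\pi}\partial\bar\partial}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\providecommand{\arxiv}[1]{\href{https://arxiv.org/abs/#1}{arXiv:#1}}

\begin{document}
\title{On the $L^4$-norm and the sup-norm of newforms of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^4$-norm of a newform of large level $N$ is expected to exceed its
$L^2$-norm by a factor of at most $N^{\eps}$. This was known on average, and
for high powers of a fixed odd prime. We prove it for every newform of weight
two, with no restriction on the level or the character. Without complex
multiplication the factor is $O((\log N)^{1/4})$. We deduce that the sup-norm
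exceeds the $L^2$-norm by a factor of at most $N^{1/4+\eps}$, again for all
levels and characters; this matches the large values found by Templier. The
proof is geometric. The mass of a newform, symmetrized under complex
conjugation, is a limit of curvature forms of \emph{arithmetically nef}
classes for which the cusps have height zero. The arithmetic Hodge index
theorem then bounds its energy.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section*{Introduction}

\subsection*{Overview}
This paper concerns the size of automorphic forms in the \emph{level aspect}.
Let $f=\sum_{n\ge1}a(n)e^{2\pi inz}$, $a(1)=1$, be a newform of weight two,
level $N$ and any character. The function $F:=y|f|$ on the upper half-plane
$\HH$ is invariant under $\Gamma_0(N)$. We write $\|F\|_r$ for its $L^r$-norm
with respect to the hyperbolic \emph{probability} measure on
$\Gamma_0(N)\backslash\HH$. Then $\|F\|_2\le\|F\|_4\le\|F\|_\infty$, and one
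asks how far apart these numbers can be as $N$ grows.\footnote{~Many authors
use the hyperbolic measure itself and take $\|F\|_2=1$. In that normalization
both of our bounds have the shape $N^{-1/4+\eps}$.}

The exponent $4$ is distinguished by T.~Watson's formula \cite{Watson}. For
prime $N$ it expresses $\|F\|_4^4$ through about $N$ central values of triple
product $L$-functions of conductor $N^5$. The Lindel\"of hypothesis for these
predicts that
\[
 \|F\|_4\ll_\eps N^\eps\,\|F\|_2 ,
\]
and the same is predicted for Maass forms and for any fixed weight
\cite{Blomer,BK}. V.~Blomer \cite{Blomer} established this bound on average
over the forms of prime level. For an individual form of prime level the
known estimates, due to S.-C.~Liu, R.~Masri and M.~Young \cite{LMY} and to
J.~Buttcane and R.~Khan \cite{BK}, lose a positive power of $N$. Recently
M.~Fischer \cite{Fischer}, following H.~Ki's work in the eigenvalue aspect
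\cite{Ki}, obtained the expected bound for trivial character and $N=p^n$, with
$p$ a \emph{fixed} odd prime.

The study of $\|F\|_\infty$ in the level aspect was begun by V.~Blomer and
R.~Holowinsky \cite{BH}. For squarefree $N$ and trivial character, G.~Harcos
and N.~Templier \cite{HT} reached the exponent $1/3$, and I.~Khayutin,
P.~Nelson and R.~Steiner \cite{KNS} lowered it to $1/4$. For general levels
and characters there are the bounds of A.~Saha \cite{Saha17} and F.~Comtat
\cite{Comtat}, whose exponents depend on the ramification and can be larger
than $1/4$.\footnote{~Several of these results are stated for Maass forms. For
high powers of a fixed prime, exponents below $1/4$ are known in some cases
(see \cite{HS}); we do not improve on those.} On the other hand, Templier
\cite{Templier} found newforms of weight two with
$\|F\|_\infty\gg N^{1/4}$.

We settle the $L^4$-problem in weight two, and we determine the best exponent
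in the sup-norm problem that is valid for all newforms of this weight. Namely,
Theorems~\ref{thm:L4} and~\ref{thm:sup} assert that
\[
 \|F\|_4\ll_\eps N^{\eps}\,\|F\|_2
 \qquad\text{and}\qquad
 \|F\|_\infty\ll_\eps N^{1/4+\eps}\,\|F\|_2
\]
for \emph{every} level and \emph{every} character. If $f$ does not have complex
multiplication, then $\|F\|_4^4\ll\|F\|_2^4\log N$ with an absolute constant.
Table~A compares these statements with the earlier ones.

\subsection*{Plan of the paper}
Section~\ref{sec:energy} contains an elementary inequality for the Dirichlet
integral of $F^2$. It holds for all cusp forms and involves no arithmetic.

In Section~\ref{sec:pre} we collect what is needed about integral models of
modular curves, their Jacobians, and intersection numbers on arithmetic
surfaces.

Section~\ref{sec:arakelov} is the main step. There we prove
Theorem~\ref{thm:mass}, which bounds the distance from the measure defined by
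$F^2$ to a standard measure in terms of a single logarithmic integral.

That integral is estimated in Section~\ref{sec:cusps}, together with the
Fourier coefficients of $f$ at all the cusps. In Section~\ref{sec:norms} we
deduce the two bounds, and also a Lindel\"of-on-average estimate for triple
product $L$-functions.

\subsection*{Methods and relation to earlier work}
The two results closest to ours for prime and squarefree levels are the
following. In both, $F=y^{k/2}|f|$ for a newform $f$ of weight $k$ and trivial
character.

\begin{theorem*}[see {\cite[Theorem 1.1]{BK}}]
Let $N$ be prime and let $k$ be sufficiently large in terms of $\eps$. Suppose
that $L(\frac12,h)\ll_{k,\eps} N^{1/4-\delta+\eps}$ for all newforms $h$ of
weight $2k$ on $\Gamma_0(N)$. Then
$\|F\|_4^4\ll_{k,\eps}N^{1/4-\delta+\eps}\|F\|_2^4$.
\end{theorem*}

\begin{theorem*}[see \cite{KNS}]
If $N$ is squarefree, then $\|F\|_\infty\ll_\eps(kN)^{1/4+\eps}\|F\|_2$.
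\end{theorem*}

The first is proved by estimating a moment of $L$-functions, and the second by
means of theta kernels and lattice point counting. We proceed differently.

In weight two the measure $|f|^2dx\,dy$ comes from a differential on the
Jacobian $J$ of $X_1(N)$, and the Hecke operators that single out this
differential are defined over $\Q$. Hence the measure, once symmetrized, is a
limit of curvature forms of rational multiples of arithmetically nef line
bundles. We intersect these bundles with the pull-back of $\OO(1)$ under the
$j$-invariant, which is represented by the cusps. The cusps are torsion in $J$,
and the N\'eron mapping property excludes any contribution from the bad fibres.
Only an archimedean integral remains, and it is controlled by the
Rankin--Selberg method. The Hodge index theorem converts this into an upper
bound for the energy of the measure. Finally, holomorphy allows us to take
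$F^2$ itself as the test function.

Several ingredients are borrowed. Varying the metric by a test function is the
device of L.~Szpiro, E.~Ullmo and S.~Zhang \cite{SUZ}. The use of the Hodge
index theorem to bound a Dirichlet energy by an intersection number is due to
A.~Chambert-Loir and A.~Thuillier \cite{CLT} (cf.\ \cite[Section 3.4]{CL}, and
\cite{FRL} for the projective line). A.~Abbes, P.~Michel and E.~Ullmo
\cite{AU,MU} combined the Manin--Drinfeld theorem with the Rankin--Selberg
method to study the Arakelov measure of $X_0(N)$, which is the \emph{average}
of the masses of all forms. Section~\ref{sec:cusps} is a classical version of
the factorization of Whittaker functions used in \cite{NPS,Saha16}; in
particular, Proposition~\ref{prop:cusps}\,(2) is a form of Saha's bound for
local Whittaker newforms. What is new is the application of the index theorem
to the mass of a single newform, and the passage from there to the $L^4$-norm.

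\begin{remark*}
The argument is specific to weight two, since it needs a nef class on the curve
with prescribed curvature. We prove nothing about higher weights or Maass
forms, and we do not obtain an asymptotic formula for $\|F\|_4^4$.
\end{remark*}

\begin{center}
\small
\begin{tabular}{|l|l|c|c|}
\hline
source & range & $\|F\|_4^4/\|F\|_2^4$ & $\|F\|_\infty/\|F\|_2$\\
\hline\hline
\cite{LMY} & $N$ prime & $N^{1/2+\eps}$ & \\
\cite{BK} & $N$ prime, large weight & $N^{1/4-\delta+\eps}$ & \\
\cite{KNS} & $N$ squarefree & $N^{1/2+\eps}$ & $N^{1/4+\eps}$\\
\cite{Fischer} & $N=p^n$, $p$ odd and fixed & $N^{\eps}$ & \\
\hline\hline
this paper & weight two, all $N$, all characters & $N^{\eps}$ & $N^{1/4+\eps}$\\
\hline
\end{tabular}

\smallskip
Table A. In the first four rows the character is trivial.
\end{center}

\section{Dirichlet integrals of cusp forms}
\label{sec:energy}

We assume throughout that $N\ge11$, since otherwise there are no cusp forms of
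weight two. Put $\Gamma:=\Gamma_1(N)$ and $Y:=\Gamma\backslash\HH$. Let
$dv:=y^{-2}dx\,dy$, and let $\nabla$ and $\Delta=y^2(\partial_x^2+\partial_y^2)$
be the hyperbolic gradient and Laplacian. For a real function $w$ on $Y$ we
write
\[
 E(w):=\int_Y|\nabla w|^2\,dv .
\]
This integral depends only on the conformal structure. Implied constants are
absolute unless a subscript says otherwise.

\begin{lemma}\label{lem:energy}
Let $f_1,\dots,f_r\in S_2(\Gamma)$ and $u:=y^2\sum_k|f_k|^2$. Then
\[
 E(u)\le\int_Yu^2\,dv .
\]
Moreover, $u$ is a uniform limit of smooth compactly supported functions of the
form $w_n=\phi_n\circ u$ with $E(w_n)\le E(u)$.
\end{lemma}

\begin{proof}
The function $\log\sum_k|f_k|^2$ is subharmonic, and $\Delta\log y^2=-2$. Thus
$\Delta\log u\ge-2$ wherever $u>0$, that is,
\[
 u\,\Delta u-|\nabla u|^2\ge-2u^2 .
\]
At a zero of $u$ both sides vanish, so the inequality holds on all of $Y$. Since
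$u$ and its derivatives decay exponentially at the cusps, we have
$\int_Yu\,\Delta u\,dv=-E(u)$. Integration gives the first claim.

For the second, choose smooth functions $\phi_n$ on $[0,\infty)$ that vanish
near $0$ and satisfy $0\le\phi_n'\le1$ and $|\phi_n(x)-x|\le1/n$. Then $w_n$
has compact support because $u$ tends to $0$ at the cusps, and
$|\nabla w_n|\le|\nabla u|$.
\end{proof}

\begin{example}\label{ex:conj}
For a newform $f$ put
$f^\rho(z):=\overline{f(-\bar z)}=\sum\overline{a(n)}e^{2\pi inz}$. This is
again a newform of level $N$. We will apply the lemma to the pair $f,f^\rho$,
for which $u$ and all the $w_n$ are invariant under $z\mapsto-\bar z$. If the
character is trivial, then $f^\rho=f$ and the inequality of the lemma is an
equality.
\end{example}

\section{Modular curves, Jacobians, N\'eron models and intersection numbers}
\label{sec:pre}

\subsection*{The curve and its $j$-invariant}
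Let $X$ be the modular curve $X_1(N)$ over $\Q$, which classifies elliptic
curves with a point of order $N$. Thus $X(\C)$ is the union of $Y$ and the
cusps, and complex conjugation acts by $z\mapsto-\bar z$. We call a function on
$X(\C)$ \emph{symmetric} if it is invariant under this action. Let $V$ be the
degree of $j\colon X\to\PP^1$, so that $\vol(Y)=\pi V/3$. Put
\[
 g:=\tfrac12\log(1+|j|^2),\qquad
 \nu:=\frac1V\cdot\frac{|j'|^2\,dx\,dy}{\pi(1+|j|^2)^2},\qquad
 H(z):=\max_{\gamma\in SL_2(\Z)}\Im\gamma z .
\]
Then $\nu$ is a smooth probability measure on $X(\C)$, the normalized pull-back
of the Fubini--Study form. As currents on $X(\C)$,
\begin{equation}\label{eq:PL}
 \ddc\,g=V\nu-[j^*\infty].
\end{equation}
On the standard fundamental domain $\FF$ of $SL_2(\Z)$ we have
$H=y\ge\sqrt3/2$. The $q$-expansion of $j$ shows that
\begin{equation}\label{eq:gnu}
 0\le g\ll H,\qquad \nu\ll V^{-1}dv .
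\end{equation}

\subsection*{The Jacobian and the Hecke algebra}
Let $J$ be the Jacobian of $X$. Define $\iota\colon X\to J$ over $\Q$ by sending
$x$ to the class of $V\cdot x-j^*\infty$. Pull-back by $\iota$ identifies the
invariant holomorphic $1$-forms on $J(\C)$ with the forms $h(z)\,dz$,
$h\in S_2(\Gamma)$. By the theorem of Manin and Drinfeld \cite{Manin,Drinfeld},
\emph{the cusps are mapped to torsion points of $J$}.

The Hecke operators $T_n$ with $(n,N)=1$ are induced by endomorphisms of $J$
defined over $\Q$ \cite[Chapters 6 and 7]{DS}. Let $\T\subset\End_\Q(J)$ be the
commutative ring they generate. Its action on $S_2(\Gamma)$ is diagonalizable,
and the joint eigenspace containing a newform $f$ of level $N$ is the line
$\C f$ \cite[Section 4.6]{Miyake}.

\subsection*{Integral models}
Let $K:=\Q(e^{2\pi i/N})$ and let $C$ be the geometrically connected curve
$X(N)$ over $K$. Forgetting part of the level structure gives a finite map
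$C\to X_K$ compatible with $j$. Let $\CC$ be the normalization of the $j$-line
$\PP^1_{\OO_K}$ in $C$, and let $\UU\subset\CC$ be the open set where $\CC$ is
smooth over $\OO_K$. It contains $C$. We need the following fact, which holds
also at the primes dividing $N$.

\begin{theorem}[see {\cite[Theorem 10.9.1]{KM}, \cite[VII.2]{DR}}]
\label{thm:KM}
The divisor $Z:=j^*\infty$ of $\CC$ is contained in $\UU$.
\end{theorem}

Note that $Z$ is finite over $\OO_K$, so it has no vertical components.

Let $\JJ$ be the N\'eron model of $J_K$ over $\OO_K$. It is quasi-projective
\cite[6.4, Theorem 1]{BLR}, and we fix an immersion
$\JJ\hookrightarrow\PP^r_{\OO_K}$. Each embedding $\sigma\colon K\to\C$ then
embeds $J(\C)$ in $\PP^r(\C)$. Let $\omega_\sigma$ be the pull-back of the
Fubini--Study form, and let $\omega$ be the average of the $\omega_\sigma$. It is
a K\"ahler form on $J(\C)$, so
\begin{equation}\label{eq:omega}
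 \omega=\omega_0+\ddc\,\psi ,
\end{equation}
where $\omega_0$ is a translation invariant K\"ahler form and $\psi$ is smooth.
None of our final estimates will depend on the choice of the immersion.

\subsection*{Intersection numbers}
Let $\XX$ be an integral scheme, projective and flat over $\OO_K$, with generic
fibre $C$. Its set of complex points $\XX(\C)$ is the disjoint union of the
curves $C_\sigma(\C)$. Metrics on line bundles are always smooth and invariant
under complex conjugation. The intersection number of two Hermitian line bundles
is symmetric and bilinear. For a non-zero section $s$ of $L$ it is given by
\begin{equation}\label{eq:int}
 \bar L\cdot\bar M=\widehat{\deg}\bigl(\bar M|_{\Div s}\bigr)
   -\int_{\XX(\C)}\log\|s\|\;c_1(\bar M)
\end{equation}
(see \cite{BGS}). We use two consequences of this formula.

First, let $\bar\OO(w)$ be the trivial bundle with $\|1\|=e^{-w}$. Its curvature
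is $\ddc w$, and
\begin{equation}\label{eq:Ow}
 \bar\OO(w)\cdot\bar M=\int_{\XX(\C)}w\,c_1(\bar M),\qquad
 \bar\OO(w)^2=-\frac1{2\pi}\int_{\XX(\C)}|\nabla w|^2 .
\end{equation}
Second, if $\bar M$ is the pull-back of $\OO(1)$, with the Fubini--Study metric,
under a morphism $\XX\to\PP^r_{\OO_K}$, then
\begin{equation}\label{eq:nef}
 \bar M^2\ge0 .
\end{equation}
Indeed, take for $s$ a coordinate that does not vanish identically on $\XX$.
Then $\|s\|\le1$ and $c_1(\bar M)\ge0$, while heights of points and degrees of
vertical curves in $\PP^r_{\OO_K}$ are non-negative.

\begin{theorem}[Hodge index theorem, see \cite{Faltings,Hriljac}]
\label{thm:hodge}
If a Hermitian line bundle $\bar D$ on $\XX$ has degree zero on $C$, then
$\bar D^2\le0$.
\end{theorem}

For arbitrary smooth metrics this is the one-dimensional case of
\cite[Theorem 1.3]{YZ}. Regularity of $\XX$ is not needed, because intersection
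numbers do not change under pull-back to a resolution.

\section{The mass of a newform: an inequality from Arakelov theory}
\label{sec:arakelov}

Let $\mu$ be a smooth non-negative $2$-form on $X(\C)$, with total mass $|\mu|$.
We say that $\mu$ has \emph{property $(*)$} if
\[
 \int w\,\mu\ \le\ |\mu|\left(\int w\,\nu+\frac{E(w)}{4\pi}\right)
   +\frac1V\int g\,\mu
 \tag{$*$}
\]
for every smooth symmetric real function $w$ on $X(\C)$. The inequality is
linear in $\mu$. Thus the property is preserved by sums and positive multiples.
Since $g$ is integrable, it is also preserved by uniform limits.

\begin{proposition}\label{prop:star}
For every $t\in\End_\Q(J)$ the form $\mu_t:=\iota^*t^*\omega_0$ has
property~$(*)$.
\end{proposition}

\begin{proof}
We may assume that $t\ne0$. Then $t\circ\iota$ is non-constant, because
$\iota^*$ is injective on invariant $1$-forms. We first prove a version of $(*)$
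with an error term for $\eta_t:=\iota^*t^*\omega$, and then remove the error by
Tate's limit argument.

\emph{The model.} By the N\'eron mapping property, the composite
\[
 C\longrightarrow X_K\xrightarrow{\ \iota\ }J_K\xrightarrow{\ t\ }J_K
\]
extends to a morphism $\UU\to\JJ\subset\PP^r_{\OO_K}$. Let $\XX$ be the closure
of its graph in $\CC\times_{\OO_K}\PP^r_{\OO_K}$. The projection $\XX\to\CC$ is
an isomorphism over $\UU$. By Theorem~\ref{thm:KM}, the pull-back of $Z$ to
$\XX$ is therefore still \emph{horizontal}; we denote it by $Z$ again.

Let $\bar M$ and $\bar L$ be the pull-backs to $\XX$ of $\OO(1)$, with the
Fubini--Study metric, from $\PP^r$ and from the $j$-line respectively. Let
$\Pi\colon\XX(\C)\to X(\C)$ be the natural map and let $\delta$ be its total
degree. The map $\Pi$ commutes with complex conjugation and has the same degree
on each component. As $\iota$ and $t$ are defined over $\Q$, the curvature of
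$\bar M$ on $C_\sigma(\C)$ is the pull-back of $\iota^*t^*\omega_\sigma$. Hence
\[
 \Pi_*c_1(\bar M)=\delta\,\eta_t,\qquad \Pi_*c_1(\bar L)=\delta V\nu .
\]
In particular $|\eta_t|$ is a positive rational number, and the $\Q$-line bundle
\[
 \bar D:=\frac1{|\eta_t|}\bar M-\frac1V\bar L
\]
has degree zero on $C$.

\emph{The intersection number.} The bundle $L$ has a section $s$ with divisor
$Z$ and $-\log\|s\|=g\circ\Pi$. Since $Z$ is horizontal,
$\widehat{\deg}(\bar M|_Z)$ is a sum, with multiplicities independent of $t$, of
the heights in $\PP^r$ of the points $t(\iota(P))$, where $P$ is a cusp. By the
Manin--Drinfeld theorem all these points lie in one finite subgroup of
$J(\overline\Q)$, whatever $t$ is. So there is a constant $A$, \emph{independent
of $t$}, for which \eqref{eq:int} gives
\[
 \bar L\cdot\bar M\le\delta\left(A+\int g\,\eta_t\right).
\]
By \eqref{eq:nef} both $\bar M^2$ and $\bar L^2$ are non-negative. Therefore
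\[
 \bar D^2\ge-\frac{2\delta}{|\eta_t|\,V}\left(A+\int g\,\eta_t\right).
\]

\emph{The index theorem.} Let $w$ be smooth and symmetric. Apply
Theorem~\ref{thm:hodge} to a multiple of $\bar D+\bar\OO(w\circ\Pi)$. By
\eqref{eq:Ow} we get
\[
 \bar D^2+2\delta\left(\frac1{|\eta_t|}\int w\,\eta_t-\int w\,\nu\right)
   -\frac{\delta}{2\pi}E(w)\le0 .
\]
Insert the lower bound for $\bar D^2$ and multiply by $|\eta_t|/2\delta$. The
result is
\begin{equation}\label{eq:approx}
 \int w\,\eta_t\le|\eta_t|\left(\int w\,\nu+\frac{E(w)}{4\pi}\right)
   +\frac1V\int g\,\eta_t+\frac AV .
\end{equation}

\emph{The limit.} Replace $t$ by $nt$ in \eqref{eq:approx} and divide by $n^2$.
Multiplication by $n$ on $J$ scales $\omega_0$ by $n^2$, so \eqref{eq:omega}
gives
\[
 n^{-2}\eta_{nt}=\mu_t+\ddc\,\psi_n,\qquad
 \psi_n:=n^{-2}\,\psi\circ(nt)\circ\iota .
\]
Thus $n^{-2}|\eta_{nt}|=|\mu_t|$, and $\psi_n\to0$ uniformly. Integration by
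parts shows that $\int w\,\ddc\psi_n\to0$. By \eqref{eq:PL} we also have
$\int g\,\ddc\psi_n\to0$. Finally $n^{-2}A\to0$, and we obtain $(*)$ for $\mu_t$.
\end{proof}

From now on $f$ is a newform of weight two and level $N$. Its \emph{mass} is the
probability measure
\[
 \mu_f:=\frac{F^2\,dv}{\int_YF^2\,dv}=\frac{|f|^2\,dx\,dy}{\int_Y|f|^2\,dx\,dy}.
\]
It is a smooth form on $X(\C)$, because $f(z)\,dz$ is holomorphic there.

\begin{theorem}\label{thm:mass}
The mass $\mu_f$ has property $(*)$.
\end{theorem}

\begin{proof}
Diagonalizing $\omega_0$, we find a basis $\{h_k\}$ of $S_2(\Gamma)$ such that
\[
 \mu_t=\sum_k|t\,h_k|^2\,dx\,dy\qquad\text{for all }t\in\T .
\]
The right side is defined for every $t$ in the real span
$\T_\R\subset\End(S_2(\Gamma))$ of $\T$. It is continuous and homogeneous of
degree two in $t$. Hence, by Proposition~\ref{prop:star}, it has property $(*)$
for all $t\in\T_\R$.

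The algebra $\T_\R$ is commutative and reduced, so it is a product of copies of
$\R$ and $\C$. The eigencharacter of $f$ factors through one of these factors,
say $\T_f$. The elements of $\T_f$ annihilate every joint eigenspace other than
$\C f$ and $\C f^\rho$.

Suppose that $\T_f=\R$. Then $f^\rho=f$, and the unit $t$ of $\T_f$ is a
projection onto $\C f$. So $\mu_t$ is a positive multiple of $\mu_f$, and we are
done.

Suppose that $\T_f\simeq\C$. Then $f^\rho\ne f$. The unit $t_1$ of $\T_f$ is a
projection onto $\C f\oplus\C f^\rho$, and there is $t_2\in\T_f$ that acts by $i$
on $f$ and by $-i$ on $f^\rho$. Write $t_1h_k=x_kf+x_k'f^\rho$. Then
$t_2h_k=i(x_kf-x_k'f^\rho)$, and the parallelogram law gives
\[
 \mu_{t_1}+\mu_{t_2}
 =2\sum_k\bigl(|x_k|^2|f|^2+|x_k'|^2|f^\rho|^2\bigr)\,dx\,dy
 =\beta\mu_f+\beta'\mu_{f^\rho}
\]
with $\beta,\beta'>0$. This form has property $(*)$. Complex conjugation
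exchanges the measures $\mu_f$ and $\mu_{f^\rho}$, whereas $w$ and $g$ are
symmetric. Thus $(*)$ for $\beta\mu_f+\beta'\mu_{f^\rho}$ is the same inequality
as $(*)$ for $(\beta+\beta')\mu_f$.
\end{proof}

\begin{remark}
On replacing $w$ by its real multiples, Theorem~\ref{thm:mass} becomes
\[
 \left|\int w\,(\mu_f-\nu)\right|^2\le\frac{E(w)}{\pi V}\int g\,\mu_f .
\]
The degree $\delta$, the constant $A$ and the immersion of $\JJ$ have all
disappeared from this inequality.
\end{remark}

\section{The mass near the cusps: Fourier coefficients}
\label{sec:cusps}

For a real matrix $\alpha$ with positive determinant and bottom row $(c,d)$, put
$f|\alpha:=\det(\alpha)(cz+d)^{-2}f(\alpha z)$. If $\gamma\in SL_2(\Z)$, then
$f|\gamma$ depends only on the bottom row $(c,d)$ of $\gamma$ modulo $N$. We
write
\[
 f|\gamma=f_{c,d}=\sum_{n\ge1}a_{c,d}(n)\,e^{2\pi inz/N}.
\]
Here $(c,d)$ runs over the $2V$ pairs modulo $N$ with $\gcd(c,d,N)=1$, and each
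coset in $\pm\Gamma\backslash SL_2(\Z)$ corresponds to two pairs. Define
\[
 B_{c,d}(n):=\frac1{\varphi(N)}\sum_{m\in(\Z/N)^\times}|a_{mc,d}(n)|^2 .
\]

\begin{lemma}\label{lem:hecke}
The following hold.
\begin{enumerate}
\item If $(m,nN)=1$, then $B_{c,d}(mn)=|a(m)|^2B_{c,d}(n)$.
\item For all $n$ we have $|a_{c,d}(n)|^2\le N^{1/2}B_{c,d}(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $a(m)f=\sum_\alpha f|\alpha$. Here $\alpha$ runs, modulo $\Gamma$ on
the left, over the integer matrices of determinant $m$ that are congruent to
$\left(\begin{smallmatrix}1&*\\0&m\end{smallmatrix}\right)$ modulo $N$. Fix
$\gamma\in SL_2(\Z)$ with bottom row $(c,d)$. As $(m,N)=1$, the matrices
$\alpha\gamma$ represent exactly once each left $SL_2(\Z)$-coset of integer
matrices of determinant $m$. So do the matrices
\[
 \beta=\begin{pmatrix}r&Nb\\0&t\end{pmatrix},\qquad rt=m,\quad 0\le b<t .
\]
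If $\alpha\gamma=\gamma'\beta$, then the bottom row of $\gamma'$ is $(tc,rd)$
modulo $N$. Summing over $b$, we find that
\[
 a(m)f_{c,d}=\sum_{rt=m}\ \sum_{b}f_{tc,rd}|\beta
 =\sum_{rt=m}r\sum_{k\ge1}a_{tc,rd}(tk)\,e^{2\pi irkz/N}.
\]
For $(m,n)=1$ only $r=1$ contributes to the $n$-th coefficient. Hence
$a_{mc,d}(mn)=a(m)\,a_{c,d}(n)$. Now take absolute values and average over the
multiples of $c$ by units.

(2) The number $|a_{c,d}(n)|$ does not change when $(c,d)$ is multiplied by a
unit, since $f$ has a character for $\Gamma_0(N)$. Nor does it change under
$(c,d)\mapsto(c,d+c)$, which translates $z$ by $1$. Put $c_1:=\gcd(c,N)$ and let
$m\in(\Z/N)^\times$. If $m\equiv1\bmod N/c_1$, then $mc\equiv c\bmod N$. If
$m\equiv1\bmod c_1$, then $m^{-1}d-d$ is a multiple of $c$ modulo $N$, and so
\[
 |a_{mc,d}(n)|=|a_{c,m^{-1}d}(n)|=|a_{c,d}(n)| .
\]
One of the numbers $c_1$ and $N/c_1$ is at most $N^{1/2}$. Thus
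$|a_{mc,d}(n)|=|a_{c,d}(n)|$ for all $m$ in a subgroup of index at most
$N^{1/2}$.
\end{proof}

Put $s_0:=1+1/\log N$ and
\[
 R(s):=\sum_{(m,N)=1}\frac{|a(m)|^2}{m^{s+1}},\qquad
 \kappa:=\operatorname*{Res}_{s=1}R(s).
\]
The next lemma is standard.

\begin{lemma}\label{lem:R}
We have $\kappa\gg_\eps N^{-\eps}$ and $R(s_0)/\kappa\ll_\eps N^\eps$. If $f$
does not have complex multiplication, then $R(s_0)/\kappa\ll\log N$.
\end{lemma}

\begin{proof}
Write $L(s)$ for the adjoint $L$-function $L(s,\Ad f)$. It has degree three and
conductor $N^{O(1)}$, its gamma factors do not depend on $f$, and its local
parameters have absolute value at most $1$. The Hecke relations give
\[
 R(s)=\frac{\zeta(s)L(s)}{\zeta(2s)}\,P(s),\qquad
 P(s):=\prod_{p\mid N}\frac1{(1+p^{-s})L_p(s)} .
\]
Here $P(1)\gg_\eps N^{-\eps}$, and $P'/P\ll\sum_{p\mid N}\log p\le\log N$ on
$[1,2]$. Hence
\[
 \kappa\gg_\eps N^{-\eps}L(1),\qquad
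 \frac{R(s_0)}\kappa\ll\frac{L(s_0)}{L(1)}\log N .
\]
We have $L(s_0)\le\zeta(s_0)^3$, and $L(1)\gg_\eps N^{-\eps}$ by
\cite{HL}.\footnote{~For forms with complex multiplication this rests on
Siegel's theorem, so the constant is ineffective.} The first two claims follow.

If $f$ does not have complex multiplication, then $\Ad f$ is cuspidal \cite{GJ}.
In this case $L(s)$ has no zero in the disc $|s-1|<c_0/\log N$, for an absolute
constant $c_0>0$. This is the classical zero-free region \cite[Chapter 5]{IK}
together with the absence of an exceptional zero (see the appendix to \cite{HL},
and \cite{HR,Banks}). By the Hadamard factorization,
\[
 \frac{L'}{L}(s)=\sum_\rho\Re\frac1{s-\rho}+O(\log N)\qquad(1\le s\le2),
\]
where $\rho$ runs over the non-trivial zeros. At $s=s_0$ the left side is
$O(\log N)$ by the Euler product, and therefore so is the sum. For
$1\le s\le s_0$ we have $|s-\rho|\ge|1-\rho|\ge c_0/\log N$, whence
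$|s_0-\rho|\ll|s-\rho|$ and
\[
 0\le\Re\frac1{s-\rho}\ll\Re\frac1{s_0-\rho}.
\]
Thus $L'/L\ll\log N$ on $[1,s_0]$, which gives $L(s_0)\ll L(1)$.
\end{proof}

\begin{proposition}\label{prop:cusps}
We have
\begin{enumerate}
\item $\displaystyle\int H\,\mu_f\ll R(s_0)/\kappa$;
\item $\displaystyle|a_{c,d}(n)|\ll N^{1/4}\kappa^{-1/2}\,\frac nN\,\|F\|_2$
for all $(c,d)$ and all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $s>1$ let
\begin{align*}
 I_{c,d}(s)&:=\int_0^\infty\frac1N\int_0^Ny^{s}|f_{c,d}(x+iy)|^2\,dx\,dy\\
 &\phantom{:}=\Gamma(s+1)\Bigl(\frac N{4\pi}\Bigr)^{s+1}
   \sum_{n\ge1}\frac{|a_{c,d}(n)|^2}{n^{s+1}} .
\end{align*}
By Rankin's theorem \cite{Rankin}, this converges and
$(s-1)I_{c,d}(s)\to\|F\|_2^2$ as $s\to1$.\footnote{~If the corresponding cusp of
$Y$ has width $\ell$, then $\ell^{1-s}I_{c,d}(s)$ is the integral of $F^2dv$
against the Eisenstein series of that cusp, whose residue at $s=1$ is
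$1/\vol(Y)$.} Let $\bar I_{c,d}$ be the average of $I_{mc,d}$ over
$m\in(\Z/N)^\times$. Lemma~\ref{lem:hecke}\,(1) gives
\[
 \bar I_{c,d}(s)=\Gamma(s+1)\Bigl(\frac N{4\pi}\Bigr)^{s+1}D_{c,d}(s)R(s),
 \qquad D_{c,d}(s):=\sum_{n\mid N^\infty}\frac{B_{c,d}(n)}{n^{s+1}} .
\]
The series $D_{c,d}$ has non-negative coefficients. Let $s$ decrease to $1$. By
monotone convergence $D_{c,d}(1)$ is finite, and
\begin{equation}\label{eq:D1}
 \Bigl(\frac N{4\pi}\Bigr)^2D_{c,d}(1)\,\kappa=\|F\|_2^2 .
\end{equation}

(1) Since $D_{c,d}(s_0)\le D_{c,d}(1)$ and $N^{s_0-1}\ll1$, we get
\[
 \bar I_{c,d}(s_0)\ll\kappa^{-1}R(s_0)\,\|F\|_2^2 .
\]
The sum of $|f_{c,d}|^2$ over all pairs has period $1$ in $x$, and $\FF$ lies in
a vertical strip of width $1$. Therefore
\[
 \int_YH^{s_0}F^2\,dv=\frac12\sum_{(c,d)}\int_\FF y^{s_0}|f_{c,d}|^2\,dx\,dy
 \le\frac12\sum_{(c,d)}I_{c,d}(s_0)=\frac12\sum_{(c,d)}\bar I_{c,d}(s_0).
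\]
The last sum has $2V$ terms. It remains to note that $H\ll H^{s_0}$ and to
divide by $\int_YF^2dv=\frac\pi3V\|F\|_2^2$.

(2) Write $n=mn'$ with $(m,N)=1$ and $n'\mid N^\infty$. Then
$B_{c,d}(n')\le n'^2D_{c,d}(1)$. The Ramanujan bound gives
$|a(m)|\le\tau(m)m^{1/2}\le2m$, where $\tau$ is the divisor function. By both
parts of Lemma~\ref{lem:hecke},
\[
 |a_{c,d}(n)|^2\le N^{1/2}|a(m)|^2B_{c,d}(n')\le4N^{1/2}n^2D_{c,d}(1),
\]
and \eqref{eq:D1} completes the proof.
\end{proof}

\section{Newforms of weight two: the fourth moment and the supremum}
\label{sec:norms}

As $F$ is invariant under $\Gamma_0(N)$, its norms may equally be computed with
the probability measure on $Y$.

\begin{theorem}\label{thm:L4}
Let $f$ be a newform of weight two, level $N$ and arbitrary character, and let
$F=y|f|$. Then for every $\eps>0$
\[
 \|F\|_4\ll_\eps N^\eps\,\|F\|_2 .
\]
If $f$ does not have complex multiplication, then
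$\|F\|_4^4\ll\|F\|_2^4\log N$.
\end{theorem}

\begin{proof}
Put
\[
 u:=\frac{y^2\bigl(|f|^2+|f^\rho|^2\bigr)}{2\int_YF^2\,dv}.
\]
The function $u$ is symmetric, and $u\,dv$ is the average of $\mu_f$ and its
image under complex conjugation. Hence
\[
 \int_Yu\,dv=1,\qquad \int u\,\mu_f=\int_Yu^2\,dv .
\]
Let $w_n$ be as in Lemma~\ref{lem:energy} (cf.\ Example~\ref{ex:conj}). These
functions are smooth and symmetric on $X(\C)$, and $E(w_n)\le\int_Yu^2dv$. Apply
Theorem~\ref{thm:mass} with $w=2\pi w_n$ and let $n\to\infty$. We get
\[
 2\pi\int_Yu^2\,dv\le2\pi\int u\,\nu+\pi\int_Yu^2\,dv+\frac1V\int g\,\mu_f .
\]
The middle term on the right is absorbed by the left side. By \eqref{eq:gnu} and
the inequality $H\ge\sqrt3/2$, it follows that
\[
 \int_Yu^2\,dv\ll\frac1V\int H\,\mu_f .
\]
Since $F^2\le2u\int_YF^2dv$, we conclude that
\[
 \frac{\|F\|_4^4}{\|F\|_2^4}
 =\vol(Y)\,\frac{\int_YF^4\,dv}{\bigl(\int_YF^2\,dv\bigr)^2}
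 \le\frac{4\pi V}3\int_Yu^2\,dv\ll\int H\,\mu_f .
\]
Both claims now follow from Proposition~\ref{prop:cusps}\,(1) and
Lemma~\ref{lem:R}.
\end{proof}

\begin{theorem}\label{thm:sup}
Let $f$ be a newform of weight two, level $N$ and arbitrary character, and let
$F=y|f|$. Then for every $\eps>0$
\[
 \|F\|_\infty\ll_\eps N^{1/4+\eps}\,\|F\|_2 .
\]
The exponent $1/4$ cannot be lowered.
\end{theorem}

\begin{proof}
Every point of $\HH$ has the form $\gamma z$ with $\gamma\in SL_2(\Z)$ and
$z=x+iy\in\FF$. If $(c,d)$ is the bottom row of $\gamma$, then
$F(\gamma z)=y|f_{c,d}(z)|$. Let $\ell\ge1$ be the least integer such that
$\gamma\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)\gamma^{-1}$
lies in $\Gamma_0(N)$.

Suppose first that $y\ge\ell$. Translation by $\ell$ multiplies $f_{c,d}$ by a
constant. So the numbers $n/N$ with $a_{c,d}(n)\ne0$ lie in a single class
modulo $1/\ell$. The corresponding numbers $\xi=ny/N$ are positive and at mutual
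distance at least $1$. By Proposition~\ref{prop:cusps}\,(2) and
Lemma~\ref{lem:R},
\[
 F(\gamma z)\ll N^{1/4}\kappa^{-1/2}\|F\|_2\sum_\xi\xi e^{-2\pi\xi}
 \ll_\eps N^{1/4+\eps}\|F\|_2 .
\]

Suppose now that $y<\ell$. Let $U$ be the open Euclidean disc of radius $y/2$
about $z$. Since $|f_{c,d}|^4$ is subharmonic,
\[
 F(\gamma z)^4\ll\int_UF(\gamma z')^4\,dv(z').
\]
The map $U\to\Gamma_0(N)\backslash\HH$, $z'\mapsto\gamma z'$, has fibres of
absolutely bounded size. For $y\le2$ this holds because $U$ lies in a fixed
compact subset of $\HH$. For $y>2$ the disc lies above the line $\Im z'=1$, so
two points of a fibre differ by a multiple of $\ell$; as $U$ has diameter
$y<\ell$, they coincide. The volume of $\Gamma_0(N)\backslash\HH$ is
$O_\eps(N^{1+\eps})$. Hence $F(\gamma z)^4\ll_\eps N^{1+\eps}\|F\|_4^4$, and
Theorem~\ref{thm:L4} gives the required bound.

For the last claim, let $N$ be a square and let the character of $f$ be
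primitive. Such forms exist for arbitrarily large $N$, and they satisfy
$\|F\|_\infty\gg N^{1/4}$ by \cite[Theorem 1.2]{Templier}. On the other hand
$\|F\|_2\ll_\eps N^\eps$, by Rankin's formula at the cusp $\infty$ and the
Ramanujan bound.
\end{proof}

By interpolation, $\|F\|_r\ll_\eps N^{1/4-1/r+\eps}\|F\|_2$ for
$4\le r\le\infty$. We end with the consequence for $L$-functions.

\begin{corollary}
Let $q$ be a prime and let $f$ be a newform of weight two on $\Gamma_0(q)$. Then
\[
 \sum_hL(\tfrac12,f\times f\times h)\ll_\eps q^{1+\eps},
\]
where $h$ runs over the newforms of weight four on $\Gamma_0(q)$. In particular,
each term is $O_\eps(q^{1+\eps})$, whereas the convexity bound is
$q^{5/4+\eps}$.
\end{corollary}

\begin{proof}
Rescale $f$ and the forms $h$ to have norm one for the Petersson product defined
by $dv$ on $\Gamma_0(q)\backslash\HH$. Watson's formula \cite[Theorem 3]{Watson}
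(cf.\ \cite[Section 3]{BK}) states that
\[
 |\langle f^2,h\rangle|^2\asymp\frac1{q^2}\cdot
 \frac{L(\frac12,f\times f\times h)}{L(1,\Ad f)^2L(1,\Ad h)} ,
\]
where both sides vanish if the root number is $-1$. The adjoint values are
$O_\eps(q^\eps)$. By Bessel's inequality and Theorem~\ref{thm:L4},
\[
 \sum_h|\langle f^2,h\rangle|^2\le\int_{\Gamma_0(q)\backslash\HH}y^4|f|^4\,dv
 \ll_\eps q^{-1+\eps}.
\]
This proves the first assertion. The second follows because all the terms are
non-negative.
\end{proof}

\end{document}
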